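\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Linear run-time of the ASAT heuristic up to the clustering scale of random KSAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ASAT, the focused local search heuristic that Ardelius and Aurell
observed to solve random KSAT in linear time at the ``FRSB threshold''
$\alpha_s(K)$ for $K\le7$. We prove that for all large $K$, and every noise
parameter $0<p\le2/K^2$, ASAT finds a solution in linear time up to
$\alpha=(2^K/K)(\ln K-\ln\ln K-35)$. To leading order this equals the
clustering threshold and the predicted $\alpha_s(K)$. It exceeds the best
published guarantee for a focused heuristic by a factor of order $\ln K$.
For $p\ge K^{-3}$ at most $N$ steps are needed, and the run-time per variable
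lies within $K^{-10}$ of a deterministic value.
\end{abstract}

\section{Introduction}
\label{s:introduction}
Stochastic local search is among the most effective ways to solve large random
satisfiability problems. The heuristics take a few lines to state, but almost
everything known about their best performance comes from simulations.

An instance of random KSAT has $N$ variables and $M=\lfloor\alpha N\rfloor$
independent clauses, each with $K$ distinct variables and random signs. For
large $K$, solutions exist up to a threshold
$\alpha_{cr}=2^K\ln2-O(1)$~\cite{DSS}. For a given heuristic one asks how large
$\alpha$ can be while the run-time stays proportional to $N$. The limit of this
regime is called the linear-time transition $\alpha_{lin}$. A heuristic is
\emph{focused} if it only flips variables of unsatisfied clauses.

The simplest focused heuristic is RandomWalksat~\cite{Pap}, which accepts every
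flip. Rate equations put its transition near $2^K/K$~\cite{BHW,SM}. Linear
run-time was proved for 3SAT below $\alpha=1.63$ by Alekhnovich and
Ben-Sasson~\cite{AB}, and for large $K$ below $2^K/(25K)$ by Coja-Oghlan and
Frieze~\cite{CF}. As far as we know, the latter is the best published guarantee
for any focused heuristic at large $K$.

Heuristics that take the energy into account do much better in experiments.
Examples are walksat~\cite{SKC}, Focused Metropolis Search~\cite{FMS} and
ASAT~\cite{AA}. ASAT accepts every flip that does not raise the energy, and any
other flip with a fixed probability $p$. Ardelius and Aurell found its run-time
to be linear and self-averaging at $\alpha=4.21$ on 3SAT. They also gave
evidence for linear behavior up to $K=7$ at $\alpha_s(K)$, the density below
which one-step replica symmetry breaking is unstable, and they expressed the
hope that ASAT could be treated analytically. Later work has brought more
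numerical evidence on focused search~\cite{Chain} and approximate dynamical
theories~\cite{ADMM}. We know of no rigorous result on ASAT.

The relevant scale at large $K$ is $2^K\ln K/K$. The cavity method predicts
this as the leading order of $\alpha_s(K)$~\cite{MMZ}. The clustering threshold,
defined by reconstruction, was recently proved to be
$(2^K/K)(\ln K+\ln\ln K+\gamma_*+o(1))$ with
$\gamma_*\approx0.871$~\cite{WYYZ1}. Coja-Oghlan's multi-phase algorithm Fix
reaches the leading order in polynomial time~\cite{Fix}. Sampling algorithms now
reach the reconstruction threshold itself~\cite{WYYZ2,GSZ}; the search guarantee
in~\cite{WYYZ2} takes time of order $N^{12}$. Low-degree algorithms fail above
about $4.911\cdot2^K\ln K/K$~\cite{BH}.

In this paper we prove that unmodified ASAT reaches this scale in linear time.
This establishes the observation of~\cite{AA}, to leading order in $\alpha$, for
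all large $K$. It improves the bound of~\cite{CF} for focused search by a factor
$(25-o(1))\ln K$. The polynomial-time algorithms of~\cite{WYYZ2,GSZ} still go
further at second order.

The proof rests on variables that have never been tried, about which the run has
learned almost nothing. Trying them lowers the energy at a known rate. The
difficulty lies in clauses that run out of such variables. There the search
needs uphill moves, which tend to be undone at once. We show that these clauses
form small components, and that a component is cleared in a time polynomial in
its size. Several ingredients are borrowed. Following a local search by deferred
decisions, and treating exceptional clauses by expansion, goes back
to~\cite{CF}. Variables whose flip breaks no clause are the basis of
Fix~\cite{Fix}. Drawing the random choices in advance is a device
of~\cite{MT}, and the order in which we clear a component is a form of the pure
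literal rule~\cite{BFU}.

\section{The ASAT heuristic}
\label{s:asat}
The energy $E(\sigma)$ is the number of clauses left unsatisfied by the
assignment $\sigma$. The heuristic is
\begin{verbatim}
sigma = random assignment
while E(sigma) > 0
    choose an unsatisfied clause C uniformly
    choose a variable y of C uniformly
    sigma' = sigma with y reversed
    if E(sigma') <= E(sigma) then sigma = sigma'
    else sigma = sigma' with probability p
\end{verbatim}
One pass through the loop is a \emph{step}. The step \emph{selects} $C$ and
\emph{tries} $y$, and $\sigma'$ is its trial assignment. The run-time $T$ is the
number of steps, including rejected ones. ``With high probability'' (w.h.p.)
refers to the instance and the run together, as $N\to\infty$ with $K,\alpha,p$
fixed.

\begin{theorem}
\label{t:main}
There is $K_0$ such that the following holds whenever $K\ge K_0$,
\[
0<\alpha\le\frac{2^K}{K}\,(\ln K-\ln\ln K-35),\qquad 0<p\le\frac{2}{K^2}.
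\]
\begin{itemize}
\item[(i)] There is a constant $c(K,p)$ such that w.h.p.\ ASAT finds a solution
within $c(K,p)N$ steps.
\item[(ii)] If $p\ge K^{-3}$, there is a constant $\tau=\tau(K,\alpha,p)$ such
that w.h.p.\ $T\le N$ and $|T/N-\tau|\le K^{-10}$. If also $\alpha\ge2^K/K$,
then $\tau\ge K^{-3}$.
\end{itemize}
\end{theorem}

The noise values tuned numerically in~\cite{AA} for $K=3,\dots,7$ all have
$K^2p$ between $1.5$ and $1.9$. The theorem thus covers the continuation of that
scaling, and every smaller positive noise.

Throughout, $K$ is larger than a suitable absolute constant, and
\[
d=K\alpha2^{-K},\quad \mu=Ke^{-d},\quad \theta=2^{-40},\quad
\delta=K^{-3},\quad \Delta=K\ln K .
\]
At a random assignment a flip breaks $d$ clauses on average, and a clause has
about $\mu$ variables whose flip breaks none. The hypothesis gives
\begin{equation}
d\le\ln K-35,\qquad 2^{50}\ln K\le\mu\le K .
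\label{e:mu}
\end{equation}

We let each clause consist of $K$ \emph{slots}, filled with independent uniform
literals, and let ASAT choose a uniform slot. The probability that no clause
repeats a variable tends to a positive constant. Statements that hold w.h.p.\
therefore carry over to the usual model. We fix the initial assignment
$\sigma_0$.

It is convenient to run ASAT in continuous time. Each clause has a Poisson clock
of rate $K$ and a \emph{tape} of independent entries. An entry is a uniform slot
together with a coin that succeeds with probability $p$. When the clock of an
unsatisfied clause rings, that clause is selected and its next entry is read.
The flip is made if it does not raise the energy or if the coin succeeds. The
resulting sequence of steps has the law of ASAT.

The \emph{weight} $w(C)$ is the least positive integer such that
\begin{itemize}
\item[(W1)] the clock of $C$ rings at most $w(C)$ times up to time $\theta$;
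\item[(W2)] every slot appears among the first $w(C)$ entries of the tape;
\item[(W3)] for every slot and every $n$, at least $pn/(2K)-w(C)$ of the first
$n$ entries show that slot with a successful coin.
\end{itemize}
The weights are independent of each other and of the formula. For an integer
$x\ge1$, the three conditions fail at the value $x$ with probabilities at most
$2e^{-x/K}$, $Ke^{-x/K}$ and $Ke^{-x}$. For the last bound, note that if $B_n$
counts the entries in question, then $\exp(pn/(2K)-B_n)$ is a supermartingale.
Hence
\begin{equation}
\Pr[w(C)>x]\le3Ke^{-x/K}.
\label{e:weight}
\end{equation}

The run up to time $\theta$ is \emph{stage I} and the rest is \emph{stage II}.
For the analysis we stop the run prematurely if stage I has made
$\lfloor\theta N\rfloor$ steps, or if stage II has tried
$\lfloor\delta N\rfloor$ distinct variables. All quantities below refer to this
stopped run, which tries at most $2\theta N$ variables. We will see that w.h.p.\
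neither limit is reached.

\section{State space structure along a run}
\label{s:structure}
In this section we describe the part of the formula that the run meets. We use
one property of the formula itself. The number of \emph{repeats} in a set of
clauses is its number of slots minus its number of distinct variables.
\begin{itemize}
\item[(S)] Every set of $s\le\sqrt N$ clauses has at most $2s$ repeats.
\end{itemize}
This holds w.h.p., since the expected number of violating sets of size $s$ is at
most $\binom Ms\binom{Ks}{2s}(Ks/N)^{2s}\le(c_Ks/N)^s$ for a constant $c_K$.
Under (S), at most $4s$ slots of such a set share their variable with another
slot of the set. We call the other slots \emph{private}.

The \emph{examined} assignments are $\sigma_0$ and the trial assignments. A
clause is \emph{dormant} until an examined assignment falsifies it. It then
\emph{wakes}, and is \emph{awake} from then on. An unsatisfied clause is always
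awake. A variable, and any slot holding it, is \emph{fresh} until the variable
is first tried. A fresh variable has had its initial value in all examined
assignments. So in an awake clause every fresh slot holds a literal that is
false under $\sigma_0$.

We measure sets of tuples of literals by their uniform probability $|\cdot|$.

\begin{lemma}
\label{l:region}
For $j\le K$, the set of $j$-tuples falsified by at least one examined
assignment has measure at most $2\theta K2^{-j}$.
\end{lemma}

\begin{proof}
The initial assignment contributes $2^{-j}$. A trial assignment differs from an
earlier examined assignment in one variable, so it adds at most $j2^{-j}/N$.
Stage I therefore adds at most $\theta K2^{-j}$. The assignments of stage II
agree outside a set of at most $\delta N$ variables. Together they contribute at
most $((1+\delta)/2)^j\le2\cdot2^{-j}$.
\end{proof}

Let $R_t$ be the set of $K$-tuples falsified by the assignments examined up to
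step $t$. We regard the examination of $\sigma_0$ as step $0$, with
$R_{-1}=\emptyset$. The \emph{history} consists of the choices made so far and
the contents of the awake clauses. The only condition that a history imposes on
a dormant clause is that it lies outside $R_t$. Given the history, the dormant
clauses are therefore independent and uniform on the complement of $R_t$. Once
the trial of step $t$ is chosen, each of them falls in a given set
$B\subseteq R_t\setminus R_{t-1}$ with probability $|B|/(1-|R_{t-1}|)$.

This has two consequences. First, for $t\ge1$ we have
$|R_t\setminus R_{t-1}|\le K2^{-K}/N$. By Lemma~\ref{l:region} and
(\ref{e:mu}), for any history and any trial,
\begin{equation}
\Pr[\text{no clause wakes}]\ge
\Bigl(1-\frac{K2^{-K}}{N(1-2\theta K2^{-K})}\Bigr)^M\ge\frac{e^{-d}}2 .
\label{e:quiet}
\end{equation}
Second, let $B_t\subseteq R_t\setminus R_{t-1}$ be determined by the history and
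the trial, and let $Y_t$ count the clauses lying in $B_0\cup\dots\cup B_t$. Then
for $z\ge1$
\begin{equation}
z^{Y_t}\exp\Bigl(-2(z-1)M\sum_{u\le t}|B_u|\Bigr)
\quad\text{is a supermartingale started at }1.
\label{e:hazard}
\end{equation}
Both statements remain true if the clauses of a fixed set are not counted.

Let $\deg(x)$ be the number of clauses containing the variable $x$ that ever
wake, and let $\omega(x)$ be their total weight. Call $x$ \emph{heavy} if
$\deg(x)>\Delta$ or if $x$ occurs in a clause of weight above $K^3$. For all
other variables, $\omega(x)\le K^5$.

\begin{lemma}
\label{l:heavy}
W.h.p.\ $\sum_{x\ \mathrm{heavy}}\omega(x)^2\le2^{-K}N$, and hence
$\sum_x\omega(x)^2\le2K^{10}N$.
\end{lemma}

\begin{proof}
Fix $r$ variables, where $r$ is a constant. Suppose that (S) holds and that all
of them have degree above $\Delta$. Choose $\lceil\Delta\rceil$ awake clauses
for each. The chosen clauses have at least $r(\Delta-1)$ repeats, so at least
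$r\Delta/3$ of them are distinct.

By Lemma~\ref{l:region} with $j=K-1$, the tuples in $\bigcup_tR_t$ that contain
one of the $r$ variables have measure at most $4r\theta K^22^{-K}/N$. Apply
(\ref{e:hazard}) to these tuples with $z=e$. The event above has probability at
most
\[
\exp\bigl(8(e-1)r\theta Kd-r\Delta/3\bigr)\le e^{-r\Delta/4}.
\]
On (S), the number of variables of degree above $\Delta$ thus has $r$th
factorial moment at most $(Ne^{-\Delta/4})^r$. It exceeds $2Ne^{-\Delta/4}$ with
probability at most $2^{-r}+o(1)$. Since $r$ is arbitrary, this probability
tends to zero. By (\ref{e:weight}) and the law of large numbers, w.h.p.\ at most
$Ne^{-\Delta/4}$ variables occur in clauses of weight above $K^3$.

Next, $\omega(x)$ is at most the total weight of all clauses containing $x$.
This total is asymptotically compound Poisson, with on average $d2^K$ terms. The
law of large numbers for its fourth power gives
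$\sum_x\omega(x)^4\le2^{5K}N$ w.h.p. By the Cauchy--Schwarz inequality the sum
over heavy variables is at most $(3e^{-\Delta/4}2^{5K})^{1/2}N\le2^{-K}N$.
\end{proof}

Call a clause \emph{exhausted} if it wakes and eventually has fewer than $K/2$
fresh slots. Two clauses are adjacent if they share a variable. The connected
components of the set of exhausted clauses are the places where the search can
be held up. The next lemma, which is the main step, shows that they are rare and
small.

\begin{lemma}
\label{l:components}
Let $f\ge1$ be a function of at most polynomial growth. W.h.p.\ every component
$Q$ has at most $\ln N$ clauses, and
\[
\sum_Qf(|Q|)\le2N\sum_{s\ge1}f(s)K^{-50s}.
\]
\end{lemma}

\begin{proof}
Fix a constant $r$ and sizes $s_1,\dots,s_r\le\lceil\ln N\rceil$ with sum $s$.
Count the $r$-tuples of disjoint connected sets of exhausted clauses with these
sizes, putting the count to zero if (S) fails. We claim that its expectation is
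at most
\begin{equation}
N^rK^{-50s}.
\label{e:moment}
\end{equation}
The lemma follows from this claim. The case $r=1$, $s=\lceil\ln N\rceil$
excludes large components. On (S), the $r$th moment of $\sum f(|Q|)$ over the
other components is at most $(N\sum_sf(s)K^{-50s})^r+O(N^{r-1})$, where the last
term collects the tuples with a repeated component. Markov's inequality for
arbitrary $r$ gives the stated bound.

To prove the claim, choose the clause indices, a spanning tree on each of the
$r$ sets, and for each tree edge two slots that are to hold the same variable.
We call these slots \emph{linked}. Each edge is realized with probability $1/N$.
The number of choices times their probability is at most
\begin{equation}
\prod_{i=1}^r\binom M{s_i}s_i^{s_i-2}\Bigl(\frac{K^2}N\Bigr)^{s_i-1}
\le N^r(e\alpha K^2)^s\le N^r(2^KK^2)^s .
\label{e:count}
\end{equation}
Let $S$ be the set of all $s$ chosen clauses, and condition on the literals in
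the linked slots. We bound the probability that (S) holds and all of $S$ is
exhausted. In that event more than $Ks/2$ slots of $S$ cease to be fresh. At
most $4s$ of them are not private. For each of the others, the first trial of
its variable comes from a clause outside $S$, or from its own clause in stage I,
or from its own clause in stage II.

\emph{Trials from outside $S$.} For this estimate only, reveal $S$ completely,
and in the other awake clauses reveal only the slots that are no longer fresh.
This information determines the run, because fresh slots of awake clauses are
false. It imposes no further condition on those slots, so their variables are
independent and uniform among the fresh variables. Each of the at most
$2\theta N$ first trials from outside $S$ therefore hits a variable of $S$ with
conditional probability at most $2Ks/N$. The probability of $Ks/10$ or more hits
is at most $(40e\theta)^{Ks/10}\le8^{-Ks}$.

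\emph{Trials in stage I.} The clocks of $S$ ring a Poisson number of times up to
time $\theta$, with mean $\theta Ks$. The probability of $Ks/10$ or more rings
is at most $(10e\theta)^{Ks/10}\le8^{-Ks}$.

Outside these two events, at least $Ks/4$ steps of stage II choose a fresh slot
of a clause in $S$. We call such steps \emph{own trials}. To cancel the factor
$2^{Ks}$ in (\ref{e:count}), we must also use that all clauses of $S$ wake.

\emph{Waking.} Suppose that $C\in S$ has $l_C$ linked slots, and put
$h_C=K2^{l_C-K}$. Let $m_C(t)$ be the measure of $R_t$ conditional on the linked
literals of $C$. Lemma~\ref{l:region}, applied to the other slots, gives
$m_C(t)\le h_C$. If $h_C\le1/2$, define $U_C(t)=2(h_C-m_C(t))$ while $C$ is
dormant and $U_C(t)=1$ once it is awake. A dormant $C$ wakes at step $t$ with
probability at most $2(m_C(t)-m_C(t-1))$, so $U_C$ is a supermartingale. If
$h_C>1/2$, put $U_C=1$.

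Given the history and the trial, different clauses respond independently. Hence
$U=\prod_{C\in S}U_C$ is a nonnegative supermartingale. It equals $1$ when all
of $S$ is awake. Since $\sum_Cl_C\le2s$, its initial value is at most
\[
u=(8K2^{-K})^s .
\]
For the same reason, $U$ stays a supermartingale when multiplied by either of
the two supermartingales below. Given the trial, their increments depend only on
clauses outside $S$.

\emph{Few guards.} Call an own trial a \emph{guard} if no clause outside $S$
wakes at that step. Let $g=\lceil\mu s/40\rceil$ and $\gamma=e^{-d}/4$. Let
$A_t$ and $G_t$ count own trials and guards. By (\ref{e:quiet}), an own trial
multiplies $(1+\gamma)^{A_t}2^{-G_t}$ on average by at most
$(1+\gamma)(1-\gamma)$, so this is a supermartingale. Multiply it by $U$ and use
the maximal inequality. The probability that all of $S$ wakes, with at least
$Ks/4$ own trials but fewer than $g$ guards, is at most
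\[
u\,2^g(1+\gamma)^{-Ks/4}\le u\,e^{g-\mu s/20}\le3u\,e^{-\mu s/40}.
\]

\emph{Many guards.} Consider a guard that chooses the literal $\ell$ of a clause
$C$. Call it \emph{spoiled} if a clause outside $S$ containing the opposite
literal $\bar\ell$ wakes later. Suppose that the guard is not spoiled and its
slot is private. Then no clause containing $\bar\ell$ ever wakes. The flip
breaks no clause and is accepted, and its variable is never tried again. Thus
$C$ is never selected again, and $S$ has at most $s$ guards of this kind. By (S),
at most $2s$ guards use slots that are not private.

So at least $g-3s$ of the first $g$ guards are spoiled. Choose a spoiling clause
for each, and let $m$ be the number of distinct clauses chosen. Together with
$S$ they have at least $g-3s$ repeats. By (S), $2(s+m)\ge g-3s$, and so
$m\ge g/4$.

A spoiling tuple contains $\bar\ell$ and is not falsified by the trial
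assignment of the guard. It must therefore contain a second literal, true in
that assignment, whose variable is tried in stage II. Each of its remaining
literals is false in some assignment of stage II. The tuples that can spoil one
guard thus have total measure at most
\[
K^2\cdot\frac1{2N}\cdot\frac\delta2\cdot\Bigl(\frac{1+\delta}2\Bigr)^{K-2}
\le\frac{2\delta K^22^{-K}}N .
\]
Apply (\ref{e:hazard}) with $z=e^8$ to the tuples that spoil one of the first
$g$ guards, and multiply by $U$. The probability that all of $S$ wakes and
$m\ge g/4$ is at most
\[
u\exp\bigl(4e^8g\,\delta Kd-2g\bigr)\le u\,e^{-g}\le u\,e^{-\mu s/40}.
\]

Adding the four cases and multiplying by (\ref{e:count}), we bound the
expectation by
\[
N^r\Bigl[2(K^24^{-K})^s+4(8K^3e^{-\mu/40})^s\Bigr].
\]
By (\ref{e:mu}) this is at most $N^rK^{-50s}$, which proves (\ref{e:moment}).
\end{proof}

\section{Time course of a solution}
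\label{s:time}
We now prove Theorem~\ref{t:main}. We work on the event that (S) and the
conclusion of Lemma~\ref{l:heavy} hold, and that Lemma~\ref{l:components} holds
for the two functions $f$ used below.

Call a step \emph{live} if the selected clause has at least $K/2$ fresh slots.
By (W2), a clause $C$ is selected in at most $w(C)$ live steps. Every step that
is not live selects an exhausted clause.

Call a live step a \emph{gain} if it tries a fresh variable and no clause wakes.
Any clause broken by the flip of a fresh variable wakes at that step. So a gain
breaks nothing and lowers the energy by at least one. By (\ref{e:quiet}), a live
step is a gain with conditional probability at least $\mu/(4K)$. Its coin
succeeds with probability $p$. By Azuma's inequality, w.h.p.\ any $m$
consecutive live steps among the first $N$ include
\begin{equation}
\text{at least }\frac{\mu m}{4K}-N^{2/3}\text{ gains and at most }
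pm+N^{2/3}\text{ successful coins.}
\label{e:azuma}
\end{equation}

\paragraph{The energy balance.}
Exhausted clauses may be selected very often, and may cause many uphill moves.
We first show that their net effect on the energy is small, whatever the value
of $p$.

Let $X$ be the set of variables that are heavy or occur in an exhausted clause.
Lemma~\ref{l:components} with $f(s)=s$ gives at most $3K^{-50}N$ exhausted
clauses. With Lemma~\ref{l:heavy},
\[
\sum_{x\in X}\omega(x)\le\Omega:=4K^{-44}N .
\]
Call a clause \emph{irregular} if it ever wakes and contains a variable of $X$.
The irregular clauses have total weight at most $\Omega$. Let $X'$ be the set of
their variables outside $X$, so that $|X'|\le K\Omega$. Let $\tilde E$ count the
unsatisfied clauses that are not irregular. Then
$\tilde E\le E\le\tilde E+\Omega$. There are three kinds of steps, according to
the variable $y$ that is tried.
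\begin{itemize}
\item If $y\in X$, then $\tilde E$ does not change.
\item If $y\in X'$, then $y$ is not heavy and lies in no exhausted clause. It is
tried at most $\omega(y)\le K^5$ times, and each trial raises $\tilde E$ by at
most $\Delta\le K^2$. All such steps together add at most $K^8\Omega$.
\item Otherwise the step is live, and it changes $\tilde E$ and $E$ equally. It
can raise them only if its coin succeeds, and then by at most $\Delta$.
\end{itemize}
A variable is fresh for only one trial, so at most $(K+1)\Omega$ gains are of
the first two kinds. Also $p\Delta\le\mu/(8K)$ by (\ref{e:mu}). Combining this
with (\ref{e:azuma}), we find that over any period containing $m$ of the first
$N$ live steps, and no others,
\begin{equation}
E_{\mathrm{end}}\le E_{\mathrm{start}}-\frac{\mu m}{8K}+K^{-20}N .
\label{e:balance}
\end{equation}

The initial energy is w.h.p.\ at most $N\ln K/K$. By (\ref{e:balance}) and
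(\ref{e:mu}), the number of live steps can never exceed
\begin{equation}
\frac{16N\ln K}{\mu}\le\frac{\theta N}{64}.
\label{e:live}
\end{equation}
In particular (\ref{e:balance}) applies to the whole run. By (W1), at most
$\Omega$ steps of stage I are not live. The limit on stage I is therefore not
reached.

\paragraph{The fast regime.}
Steps occur at rate $KE$, and stage I has fewer than $N$ of them. So w.h.p.\ the
number of steps in any time interval of stage I is within $N^{2/3}$ of
$K\int E\,dt$ over that interval.

Suppose that the energy is $E_*\ge K^{-15}N$ at some time before
$\theta-32/\mu$, and that it stays above $E_*/2$ for a further time $32/\mu$.
This interval then contains at least $16KE_*/\mu-\Omega-N^{2/3}$ live steps, and
(\ref{e:balance}) makes the final energy negative. Hence the energy is halved
within time $32/\mu$. At most $16\log_2K$ halvings bring it below $K^{-15}N$. By
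(\ref{e:mu}) they take a total time less than $\theta$.

Apply (\ref{e:balance}) from the moment when the energy is first below
$K^{-15}N$. It shows that stage II has at most $K^{-14}N$ live steps. Its other
steps try only variables of $X$. Stage II thus tries at most
$K^{-14}N+\Omega<\lfloor\delta N\rfloor$ distinct variables, and the second
limit is not reached either. The stopped run is the true run of ASAT.

\paragraph{The slow regime.}
It remains to count the steps spent on exhausted clauses. This is the only place
where we need $p>0$. Let $n(C)$ be the number of times that $C$ is selected. If
$C$ is not exhausted, then $n(C)\le w(C)$.

Let $\ell$ be a literal of $C$. Every tape entry of $C$ that shows its slot with
a successful coin makes $\ell$ true. Between two such entries $\ell$ must be
made false again, by a step that selects a clause containing $\bar\ell$. By
(W3),
\begin{equation}
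n(C)\le\frac{2K}p\Bigl(w(C)+1+\sum_{D\ni\bar\ell}n(D)\Bigr).
\label{e:local}
\end{equation}

Take a component $Q$ with $s\le\ln N$ clauses, and remove its clauses in rounds.
In each round, remove every clause that has a slot which is private among the
remaining clauses. By (S), at most a fraction $4/K$ of the remaining clauses has
no such slot. So there are at most $1+\log_2s$ rounds.

For each removed clause, apply (\ref{e:local}) to the literal in such a slot.
The clauses $D$ that contribute are either not exhausted or were removed in an
earlier round. Within one round the literals belong to distinct variables, so
each $D$ contributes at most $K$ times. Let $W_0$ be the sum of $\omega(x)$ over
the variables of $Q$. It bounds the total weight of $Q$ and its awake neighbors.
Let $W_j$ be $W_0$ plus the sum of $n(C)$ over the clauses removed in the first
$j$ rounds. Then
\[
W_j\le W_{j-1}+\frac{2K^2}p\,W_{j-1}\le\Gamma W_{j-1},
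\qquad \Gamma=\frac{4K^2}p .
\]
Thus $Q$ is selected at most $\Gamma^{1+\log_2s}W_0$ times, and the factor in
front of $W_0$ is polynomial in $s$.

Different components have disjoint sets of variables. Put
$f(s)=Ks\,\Gamma^{2(1+\log_2s)}$. The Cauchy--Schwarz inequality and
Lemmas~\ref{l:heavy} and~\ref{l:components} give
\begin{equation}
\sum_{C\ \mathrm{exhausted}}n(C)
\le\Bigl(\sum_Qf(|Q|)\Bigr)^{1/2}\Bigl(\sum_x\omega(x)^2\Bigr)^{1/2}
\le2K^5\Bigl(\sum_{s\ge1}f(s)K^{-50s}\Bigr)^{1/2}N .
\label{e:slow}
\end{equation}
The series converges for every $p>0$. By (\ref{e:live}) and (\ref{e:slow}) the
run makes at most $c(K,p)N$ steps. It was not stopped prematurely, so it ends in
a solution. This proves part (i).

\paragraph{Self-averaging.}
Now let $p\ge K^{-3}$. Then $\Gamma\le K^6$ and $f(s)\le Ks\,K^{12s}$, so the
right side of (\ref{e:slow}) is at most $K^{-13}N$. With (\ref{e:live}) this
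gives $T\le N$. It also shows that at most $K^{-12}N$ steps are made after time
$\theta$. We therefore only need to show that the number $T_\theta$ of steps up
to time $\theta$ satisfies $T_\theta/N\to\tau$ in probability, for some constant
$\tau$.

This follows from locality. Here we consider the run without premature stopping.
The outcome of a ring of a clause $D$ depends on its tape, on the adjacent
clauses, and on the outcomes of earlier rings within distance two of $D$. Follow
these dependencies backwards from a clause $C$. If they stay within distance
$2j$ of $C$, then the number of selections of $C$ up to time $\theta$ is
determined by the ball of radius $2j+1$, with its clocks, tapes and initial
values.

Otherwise, take a shortest chain of dependencies that leaves the ball of radius
$2j$. It has more than $j$ links. Since it has no shortcuts, its clauses and the
clauses connecting them are all distinct. The expected number of such chains
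with $j$ links, starting at $C$, is at most
\[
(\alpha K^2+\alpha^2K^4)^j\,\frac{(K\theta)^{j+1}}{(j+1)!},
\]
which tends to zero as $j\to\infty$, uniformly in $N$. The number of selections
of $C$ is bounded by a Poisson number of rings. So, up to an arbitrarily small
error in mean, $T_\theta/N$ is an average of a function of bounded
neighborhoods. Such averages converge in probability on sparse random formulas,
and hence so does $T_\theta/N$.

Finally, each initially unsatisfied clause contains a variable that is tried.
The initial energy is therefore at most $\Delta T+2^{-K}N$. If $d\ge1$, it is
also w.h.p.\ at least $0.9N/K$. Then $T\ge N/(2K^2\ln K)$, and so
$\tau\ge K^{-3}$. This completes the proof of Theorem~\ref{t:main}.\qed

\section{Discussion}
\label{s:discussion}
We have proved that ASAT solves random KSAT in linear time up to a density
$(1-o(1))\,2^K\ln K/K$, for large $K$. A heuristic that looks at one variable per
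step, and only at the sign of the energy change, thus matches the clustering
threshold to leading order.

The proof gives noise a limited role. Moves that do not raise the energy remove
almost all unsatisfied clauses. Uphill moves are needed only on small
components. Their barriers, counted in rounds, grow at most logarithmically with
their size, so any positive noise clears them in linear total time. The upper
limit $p\le2/K^2$ keeps the damage from uphill moves below the rate of gains.

Several questions remain open. The constant $K_0$ is very large, and the theorem
says nothing about $\alpha=4.21$ on 3SAT or about the other small values of $K$
simulated in~\cite{AA}. Self-averaging is proved to relative precision $K^{-7}$
for $\alpha\ge2^K/K$, and not as an exact limit at fixed $K$. We have not shown
that $\alpha_{lin}$ exceeds $\alpha_s$. Our density also lies below that of the
polynomial-time algorithms of~\cite{WYYZ2,GSZ}, by $(2\ln\ln K+O(1))2^K/K$.

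The last gap has a visible source. We used only that moves at constant energy do
no harm, and took no credit for them. A clause has about $d\mu$ variables whose
flip breaks exactly one clause, and this number stays above one until $d$ is
close to $\ln K+\ln\ln K$. We conjecture that these moves carry ASAT to the
clustering threshold at second order as well.

\end{document}
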